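# Crystallization of magnetic skyrmions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the standard energy of a planar chiral magnet, with exchange, Dzyaloshinskii–Moriya and Zeeman terms. We prove that the uniform state is the ground state exactly down to the field at which the energy of one skyrmion vanishes. In an interval below that field the ground state is an exactly periodic hexagonal skyrmion lattice. It is unique up to rigid motions among periodic fields of all periods and degrees. The transition is continuous, and the lattice spacing diverges logarithmically. We also prove exact crystallization at every sufficiently small prescribed density of topological charge. Finally, minimizers of degree $d$ in large domains split into $d$ unit skyrmions located at an optimal disc packing.

## 1. Introduction

Let $n=(0,0,1)$ and $\kappa>0$. For maps $u=(u',u_3)$ from a planar domain or a flat torus to $\mathbb S^2$, set
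$$
E(u)=\int e(u),\qquad e(u)=\tfrac12|\nabla u|^2-2\kappa\,u'\cdot\nabla u_3+\tfrac12|u-n|^2. \tag{1.1}
$$
Up to a dilation, a quarter turn of $u'$ and a divergence, this is
$$\int \tfrac12|\nabla u|^2+\kappa_0\,u\cdot\operatorname{curl}u+h(1-u_3),\qquad \kappa=\kappa_0/\sqrt h,$$
the continuum energy of Briani, Cicalese and Kreutz [BCK]. Increasing $\kappa$ corresponds to lowering the field $h$. We normalize the degree so that a skyrmion has degree one:
$$N(u)=\frac1{4\pi}\int J(u),\qquad J(u)=-u\cdot(\partial_1u\times\partial_2u).$$

The central prediction of this model, due to Bogdanov, Yablonskii and Hubert [BY, BH], is that skyrmions condense into a hexagonal lattice below a critical field. Numerically the critical field is $h\approx0.801\,\kappa_0^2$. The evidence has been formal or numerical, and it is not unanimous. The variational computation [HZ] finds a first-order transition. The study [Le] reports that a square lattice replaces the hexagonal one just before saturation.

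### Previous results

*One skyrmion.* Melcher [M] proved that degree-one minimizers exist in the plane for $\kappa<1$. Li and Melcher [LM] proved local minimality of the axisymmetric skyrmion for small $\kappa$. Duan [D] recently proved by calibration that it is the unique minimizer, up to translation, for $\kappa\le\kappa_*$, where $\kappa_*\in(1,4/\pi)$ is defined in Section 2. Calibrations for other potentials are due to Di Fratta, Muratov, Simon and Slastikov [DMSS] and to Li [Li].

*Several skyrmions.* For an easy-axis potential, Muratov, Simon and Slastikov [MSS] proved that higher-degree minimizers exist in suitable bounded domains and concentrate at points. A $\Gamma$-convergence version is proved in [BCK]. Both papers leave open whether the points carry degree one, and both identify the interaction of skyrmions as the missing ingredient. That interaction was computed formally in [F]. On tori, even the existence of minimizers of given degree is open in general [SSW].

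*Crystallization.* Planar crystallization theorems concern point particles or limiting models; see [HR, T]. The universal optimality of the triangular lattice, announced in [O], and the Coulomb result [MS] are of this kind. They do not apply to (1.1), where the particles must first be shown to exist and their energy is not a sum over pairs. We do not use them.

### New results

An isometry $g$ of $\mathbb R^2$ with linear part $O$ acts on $\mathbb R^3$-valued fields by $g\cdot u=(Ou',u_3)\circ g^{-1}$. This action preserves $E$ and $N$. We call $u$ and $g\cdot u$ *congruent*.

Let $\Lambda_\ell$ be the triangular lattice of spacing $\ell$. A *hexagonal crystal of spacing $\ell$* is a smooth critical point of (1.1) that is invariant under all symmetries of $\Lambda_\ell$ and has degree one per cell.

A *periodic map* is an element of $H^1(T;\mathbb S^2)$ for some flat torus $T=\mathbb R^2/\Gamma$. Its mean energy is $\bar E(u)=E(u)/|T|$. Let $E_1=E_1(\kappa)$ denote the energy of the axisymmetric skyrmion.

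**Theorem 1 (ground states).** *The function $E_1$ has a unique zero $\kappa_c$ in $(0,\kappa_*)$. There is $\kappa_1>\kappa_c$ such that the following hold.*

*(a) If $\kappa\le\kappa_c$, then $\bar E(u)\ge0$ for every periodic map, with equality only for $u\equiv n$.*

*(b) If $\kappa_c<\kappa<\kappa_1$, there is a hexagonal crystal $u_\ell$, of spacing $\ell=\ell(\kappa)$, such that*
$$\bar E(u)\ge\bar E(u_\ell)$$
*for every periodic map $u$, whatever its period lattice and degree. Equality holds if and only if $u$ is congruent to $u_\ell$. Moreover, every $u\in H^1_{\rm loc}(\mathbb R^2;\mathbb S^2)$ satisfies*
$$\liminf_{R\to\infty}R^{-2}\int_{(-R/2,R/2)^2}e(u)\ge\bar E(u_\ell).$$

*(c) As $\nu=\kappa-\kappa_c\downarrow0$, with $M=-E_1'(\kappa_c)>0$,*
$$\ell=|\log\nu|+\tfrac12\log|\log\nu|+O(1),\qquad \bar E(u_\ell)=-\Big(\frac{2M}{\sqrt3}+o(1)\Big)\frac{\nu}{|\log\nu|^2}.$$

Thus, for (1.1), the transition is continuous and no square phase is adjacent to it. Theorem 1 follows from a sharp inequality that holds on both sides of $\kappa_c$. Put
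$$W(r)=2\pi A^2K_0(r),$$
where $K_j$ are the modified Bessel functions and $A>0$ is the tail amplitude in (2.5).

**Theorem 2 (crystallization at low density).** *Let $K\subset(0,\kappa_*)$ be compact. There is $\ell_0$ such that, for $\kappa\in K$ and $\ell\ge\ell_0$, there are a hexagonal crystal $u_\ell$ of spacing $\ell$ and numbers*
$$\varepsilon_\ell=(\tfrac32+o(1))\,\ell\,W(\ell),\qquad p_\ell=(\sqrt3+o(1))\,W(\ell)/\ell, \tag{1.2}$$
*continuous in $\ell$, with the following property. For every flat torus $T$ and every $u\in H^1(T;\mathbb S^2)$,*
$$E(u)\ge(E_1+\varepsilon_\ell)\,N(u)-p_\ell\,|T|. \tag{1.3}$$
*Equality holds if and only if $u$ is congruent to $u_\ell$.*

In particular, if $\Gamma\subset\Lambda_\ell$ has index $d$, the minimizers of degree $d$ on $\mathbb R^2/\Gamma$ are exactly the $\Gamma$-periodic maps congruent to $u_\ell$. The threshold $\ell_0$ does not depend on $d$.

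**Theorem 3 (confined skyrmions).** *Let $0<\kappa<\kappa_*$, let $d\ge1$, and let $\Omega$ be a bounded Lipschitz domain. Let $r_d$ be the largest radius for which $\Omega$ contains $d$ disjoint open discs of that radius.*

*For large $R$, the energy has a minimizer among maps of degree $d$ equal to $n$ outside $R\Omega$. Every minimizer is $o(1)$-close, in $H^1$ on each unit disc, to a superposition of $d$ unit skyrmions centered at points $x_1,\dots,x_d$. The discs of radius $r_d-O(R^{-1}\log R)$ about the points $x_i/R$ are disjoint and lie in $\Omega$.*

Theorem 3 answers the splitting question for (1.1) when $\kappa$ stays fixed. It does not cover the scaling of [BCK, MSS], in which the effective $\kappa$ tends to zero. We also make no claim about dense lattices, far from $\kappa_c$.

### Outline

The calibration writes $E=E_1N+D$ with $D\ge0$. Section 3 shows that its range of validity contains $\kappa_c$, which [D] observes only numerically. Section 4 constructs $u_\ell$. Section 5 shows that minimizers of $D-\varepsilon N$ consist everywhere of well separated skyrmions, uniformly in the size of the torus. Section 6 compares such a map with an ansatz that has finite range and is *exact* on the lattice. This reduces (1.3), with no error term, to an inequality for a single Voronoi cell.

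## 2. The single skyrmion

With $r=|x|$, the axisymmetric skyrmion is $U(x)=(\sin\theta(r)\,x/r,\ \cos\theta(r))$, where
$$\theta''+\frac{\theta'}r-\frac{\sin\theta\cos\theta}{r^2}+\frac{2\kappa\sin^2\theta}r-\sin\theta=0,\qquad\theta(0)=\pi,\quad\theta(\infty)=0,\quad\theta'<0. \tag{2.1}$$
It is a smooth diffeomorphism onto $\mathbb S^2\setminus\{n\}$. Define $P=(P_1,P_2)$ and $\omega$ on $\mathbb S^2$ by
$$P_j(U(x))=\partial_jU(x),\qquad \omega(U(x))=\frac{\theta'^2+r^{-2}\sin^2\theta-2(1-\cos\theta)}{2|\theta'|\,r^{-1}\sin\theta}, \tag{2.2}$$
with $P(n)=0$ and $\omega(n)=\frac12$. We use the following results of [D], translated to our sign conventions. The function $H$ there is our $-\omega$.

**Theorem A (Duan).**

*(i) For $0<\kappa\le\sqrt2$, problem (2.1) has a unique finite-energy solution. It is determined by its slope $-\theta'(0)>0$. The slope is continuous and strictly decreasing in $\kappa$, and equals $1$ at a point $\kappa_*\in(1,4/\pi)$.*

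*(ii) For $\kappa\le\kappa_*$, the map $U$ minimizes $E$ among degree-one maps with $u-n\in H^1(\mathbb R^2)$. The function $\omega$ is continuous and $|\omega|\le1$. If $\kappa<\kappa_*$, then $\max|\omega|<1$.*

*(iii) For $\kappa\le\kappa_*$ there is a Lipschitz map $\Phi:\mathbb S^2\to\mathbb R^2$ such that every smooth $u$ satisfies, almost everywhere,*
$$e(u)=\omega(u)J(u)+\operatorname{div}\Phi(u)+\mathfrak d(u),\qquad \mathfrak d(u)=\tfrac12|Y|^2+\omega(u)\,u\cdot(Y_1\times Y_2), \tag{2.3}$$
*where $Y_j=\partial_ju-P_j(u)$.*

Write $D(u;B)=\int_B\mathfrak d(u)$. Integrate (2.3), using the degree formula and the density of smooth maps [SU]. On a torus, or on the plane with $u-n\in H^1$, this gives
$$E(u)=E_1N(u)+D(u),\qquad E_1=\int_{\mathbb S^2}\omega. \tag{2.4}$$

We record some consequences, locally uniformly in $\kappa$. By (i) and continuous dependence on initial data, $U$ depends continuously on $\kappa$ in $C^k_{\rm loc}$. By monotonicity, $\theta(r)\to0$ locally uniformly in $\kappa$.

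For $r\ge1$, equation (2.1) reads $\theta''+\theta'/r=(1+r^{-2}+O(\theta))\theta$. The maximum principle gives $\theta\le Ce^{-3r/4}$. Variation of constants then gives
$$|\partial_r^k(\theta-AK_1)|\le C_ke^{-3r/2}\quad(r\ge1),\qquad c\le A\le C. \tag{2.5}$$
Hence $U-n$ is continuous in $\kappa$ in every $H^k$, and $\omega$ is jointly continuous. On compact subsets of $(0,\kappa_*)$ we therefore have
$$c\,|\nabla u-P(u)|^2\le\mathfrak d(u)\le|\nabla u-P(u)|^2. \tag{2.6}$$

The field $P$ is Lipschitz on $\mathbb S^2$. Indeed, it is smooth away from $n$. For large $r$, the derivatives of $\nabla U$ with respect to $r$ and to the polar angle are $O(\theta)$, while those of $U$ are orthogonal and have length comparable to $\theta$.

Finally, the singular values $|\theta'|$ and $\sin\theta/r$ of $\nabla U$ are at least $c\theta/(1+r)$, and $\theta(r)\le C\theta(r+1)$. Pulling back by $U$ a shortest arc from $U(x)$ to $U(x')$, we find
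$$|U(x)-U(x')|\ge c\,\frac{\theta(|x|)}{1+|x|}\min\{1,|x-x'|\}. \tag{2.7}$$
This includes $x'=\infty$, where $U=n$. We write $U_a=U(\cdot-a)$ and $U_\infty\equiv n$.

## 3. The critical coupling lies in the calibrated range

**Proposition 3.1.** *The function $E_1$ is $C^1$ on $(0,\kappa_*]$, with $E_1'<0$. It vanishes at some $\kappa_c\in[1,\kappa_*)$.*

*Proof.* Use the skyrmion for one value of $\kappa$ as a competitor for another. Together with continuity in $\kappa$, this gives $E_1'=-2\int U'\cdot\nabla U_3<0$. For $\kappa<1$ the energy is positive on nonconstant maps [M]. It remains to show that $E_1(\kappa_*)<0$.

For any decreasing profile, use $\sigma=\sin(\theta/2)\in(0,1)$ as the independent variable. Put
$$t=1-\sigma^2,\qquad r=2\sqrt t\,R(\sigma),\qquad\gamma=R\,|d\theta/dr|.$$
Then $\sin\theta/r=\sigma/R$. With primes now denoting $d/d\sigma$,
$$(tR^2)'=-2R^2/\gamma,\qquad\text{that is,}\qquad t(\log R)'=\sigma-1/\gamma, \tag{3.1}$$
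and
$$\frac E{4\pi}=\int_0^1\Big(\gamma+\frac{\sigma^2}\gamma+4\sigma tR^2-16\kappa\sigma^2tR\Big)d\sigma.$$

*Case 1: $\kappa_*^2\ge1.26$.* Take the trial profile $R=b\sigma^{-1/4}$, for which $\gamma=4\sigma/(1+3\sigma^2)$. Then
$$\frac E{4\pi}=\frac23\log4+\frac5{16}+\frac{32}{21}b^2-\frac{512}{209}\kappa_* b.$$
The minimum over $b$ is
$$\frac23\log4+\frac5{16}-\frac{43008}{43681}\kappa_*^2<1.237-1.240<0.$$
By minimality, $E_1(\kappa_*)<0$.

*Case 2: $\kappa_*^2<1.26$.* Consider the solution of (2.1) for $\kappa=\kappa_*$. Its slope is one, so $R(1)=\gamma(1)=1$. Equation (2.1) becomes
$$\big(t(\gamma^2-\sigma^2)\big)'=8\sigma tR(R-2\kappa\sigma)\ge-8\kappa^2\sigma^3t.$$
Integrating from $\sigma$ to $1$ gives
$$\gamma^2\le\sigma^2+\tfrac23\kappa^2t(1+2\sigma^2)\le1+tz,\qquad z=\frac{42\sigma^2-4}{25}.$$
Thus $\gamma\le1+tz/2$ and $1/\gamma\ge2-\gamma\ge1-tz/2$.

By (2.2), (2.4) and $\omega\le1$,
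$$1-\frac{E_1}{4\pi}=\int_0^1(1-\omega)\,2\sigma\,d\sigma\ge\int_{1/3}^1\frac{4\sigma^2R^2-(\gamma-\sigma)^2}\gamma\,d\sigma.$$
Let $Q=\frac{80}{81}-t^2$. Use (3.1) to integrate by parts, apply $R^2\ge1+2\log R$, and integrate by parts again:
$$\int_{1/3}^1\frac{4\sigma^2R^2}\gamma=Q(\tfrac13)R(\tfrac13)^2+\int_{1/3}^1Q'R^2\ge\frac{80}{81}+2\int_{1/3}^1\frac Qt\Big(\frac1\gamma-\sigma\Big).$$
The total coefficient of $1/\gamma$ is now $2Q/t-\sigma^2$, which is positive on $[\frac13,1)$. Inserting the bounds on $\gamma$ and $1/\gamma$ yields
$$
\begin{aligned}
-\frac{E_1}{4\pi}&\ge-\frac1{81}+\int_{1/3}^1\Big[\frac{2Q}{1+\sigma}-(1-\sigma)^2-\Big(Q+\frac{t^2}2\Big)z\Big]d\sigma\\
&=-\frac1{81}+\Big(\frac{160}{81}\log\frac32-\frac8{27}\Big)-\frac8{81}-\frac{106672}{273375}>0.003.\qquad\square
\end{aligned}
$$

## 4. Superpositions and the crystal

From now on $\kappa$ lies in a compact set $K\subset(0,\kappa_*)$ and $\ell$ is large. Constants, and $o(1)$ terms as $\ell\to\infty$, are uniform in $\kappa$, in the torus and in the configuration. We write $\tilde O(f)$ for a quantity bounded by $C\ell^Cf$, and we set
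$$\delta=e^{-0.55\ell}.$$
The error $\delta^2$ is exponentially smaller than $W(\ell)\asymp\ell^{-1/2}e^{-\ell}$.

We identify objects on $T=\mathbb R^2/\Gamma$ with their periodic lifts. Integrals, and sums $\sum_x$ over a periodic set, are taken over one period.

### 4.1 An exact expansion

The energy is a quadratic form in $u-n$, with associated operator $\mathcal Lv=-\Delta v+v+2\kappa(-\nabla v_3,\operatorname{div}v')$. For a $C^2$ map $w$ into $\mathbb S^2$, define
$$\lambda_w=w\cdot\mathcal L(w-n),\qquad\rho_w=\mathcal L(w-n)-\lambda_ww,$$
$$H_w(\phi)=\int h_w(\phi),\qquad h_w(\phi)=|\nabla\phi|^2+(1-\lambda_w)|\phi|^2-4\kappa\,\phi'\cdot\nabla\phi_3.$$
The Euler–Lagrange equation is $\rho_w=0$. If $u=w+\phi$ is also sphere-valued, then $w\cdot\phi=-\frac12|\phi|^2$. As in [LM], it follows that
$$E(u)=E(w)+\int\rho_w\cdot\phi+\tfrac12H_w(\phi). \tag{4.1}$$

Fix a nonzero radial function $0\le\zeta\in C_c^\infty(B_1)$. To control translations we use
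$$m_x(\phi)=\Big(\int\zeta(\cdot-x)\,\phi\cdot\partial_jU_x\Big)_{j=1,2}.$$

### 4.2 Superpositions

Let $\hat U$ be the axisymmetric map with profile $\theta(r)\beta(r-0.55\ell)$. Here $\beta$ is a fixed smooth cutoff, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. Put $v_x=\hat U(\cdot-x)-n$.

Call $X\subset\mathbb R^2$ *sparse* if its points are at least $0.98\ell$ apart. For such $X$ set
$$w_X=\Pi\Big(n+\sum_{x\in X}v_x\Big),\qquad\Pi(v)=v/|v|,$$
where this sum runs over all of $X$.

Since $0.55\sqrt3<0.98$, no three of the supports meet. A point lying in two supports is at distance at least $0.43\ell$ from both centers. The map $w_X$ takes the value $-n$ exactly on $X$, and it equals $U_x$ near each $x\in X$. So its degree is the number of points.

**Lemma 4.1.** *Let $X$ be sparse.*

*(a) The residual $\rho_{w_X}$ is $O(\delta)$. So are its derivatives of any fixed order with respect to the space variable and the points of $X$.*

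*(b) There is a smooth function $W_\ell$ on $[0.98\ell,\infty)$, vanishing beyond $1.1\ell$, such that for periodic $X$*
$$E(w_X)=\sum_x\Big(E(\hat U)+\tfrac12\sum_{y\in X\setminus\{x\}}W_\ell(|x-y|)\Big).$$

*(c) We have $E(\hat U)=E_1+\tilde O(\delta^2)$, $W_\ell=W+\tilde O(\delta^2)$, and $\|W_\ell-W\|_{C^2}\le e^{-1.07\ell}$.*

*Proof.* (a) The residual of $\hat U$ is supported in the cutoff annulus, where it is $O(\delta)$. Suppose two supports overlap, with centers $x_1,x_2$, and put $r_i=|\cdot-x_i|$ and $v_i=v_{x_i}$. The residual is a smooth function of the 2-jet of $v_1+v_2$ that vanishes at zero. It therefore differs from the sum of the two individual residuals by $O(e^{-r_1-r_2})=O(e^{-0.98\ell})$. The same reasoning applies to derivatives.

(b) Put $W_\ell(|x_1-x_2|)=E(w_{\{x_1,x_2\}})-2E(\hat U)$. The formula holds because there are no triple overlaps.

(c) The first estimate follows from (2.5). For the second, note that $e(\Pi(n+v))=\frac12(|\nabla v'|^2+|v'|^2)$ up to terms of order three in $(v,\nabla v)$. Hence
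$$W_\ell=\int(\nabla v_1':\nabla v_2'+v_1'\cdot v_2')+\tilde O(e^{-1.41\ell}).$$

Let $G_i=K_0(r_i)$ and $f_i=-A\nabla G_i$, so that $(1-\Delta)f_i=0$ away from $x_i$. By (2.5), for $r_i\ge1$ the difference $v_i'-f_i$ and its derivatives are
$$O\big(e^{-3r_i/2}+e^{-r_i}\mathbf 1_{\{r_i\ge0.55\ell-1\}}\big).$$
Let $\Sigma$ be the bisector of $x_1$ and $x_2$, with unit normal $\mathbf e$ pointing towards $x_2$. On the half-plane containing $x_i$, integrate by parts so that both derivatives fall on $v_i'$. This gives
$$W_\ell=\int_\Sigma(f_2\cdot\partial_{\mathbf e} f_1-f_1\cdot\partial_{\mathbf e} f_2)+\tilde O(\delta^2).$$
To check the error, consider the side $r_1\le r_2$. On the overlap and on $\Sigma$ we have $\frac32r_1+r_2\ge1.19\ell$. Where $r_1\ge0.55\ell-1$, both factors are $O(\delta)$.

For a fixed line $\Sigma$ separating $x_1$ from $x_2$, Green's formula gives
$$\int_\Sigma(G_2\partial_{\mathbf e} G_1-G_1\partial_{\mathbf e} G_2)=-2\pi K_0(|x_1-x_2|).$$
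Apply $A^2\nabla_{x_1}\cdot\nabla_{x_2}$ and use $\Delta K_0=K_0$. The main term is thus $W(|x_1-x_2|)$.

Finally, every derivative of $W_\ell-W$ is $\tilde O(1)$. On unit intervals we have $\|f\|_{C^2}\le C_k\|f\|_{C^0}^{1-2/k}\|f\|_{C^k}^{2/k}$. Taking $k=200$ gives the $C^2$ bound. $\square$

**Lemma 4.2.** *There are $c,C>0$ with the following property. Let $X$ be sparse and $\Gamma$-periodic, and let $w:T\to\mathbb S^2$ satisfy $\|w-w_X\|_{C^2}\le c$. Then for all $\phi\in H^1(T;\mathbb R^3)$,*
$$H_w(\phi)+C\int(w\cdot\phi)^2+C\sum_x|m_x(\phi)|^2\ge c\|\phi\|_{H^1}^2. \tag{4.2}$$

*Proof.* We first treat one skyrmion in the plane, linearizing the calibration as in [Li]. Let $\phi\in C_c^\infty$ with $U\cdot\phi=0$. Apply (2.4), (2.6) and (4.1) to $\Pi(U+s\phi)$ and let $s\to0$. We get
$$H_U(\phi)\ge c\sum_j\int|\partial_j\phi-dP_j(U)\phi|^2.$$
By density this holds for all tangent $H^1$ fields. Writing $\phi=(\xi\cdot\nabla)U$, we have $\partial_j\phi-dP_j(U)\phi=(\partial_j\xi\cdot\nabla)U$. So $H_U(\phi)=0$ forces $\xi$ to be constant, and then $m_0(\phi)=0$ forces $\xi=0$.

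Suppose (4.2) fails for $w=U$. Then there are $\phi_k\rightharpoonup\phi$ with $\|\phi_k\|_{H^1}=1$ such that
$$\limsup H_U(\phi_k)\le0,\qquad \|U\cdot\phi_k\|_{L^2}\to0,\qquad m_0(\phi_k)\to0.$$
Since $U-n$ decays, the third component $U\cdot\phi_k-(U-n)\cdot\phi_k$ of $\phi_k$ converges strongly in $L^2$. Since $\lambda_U$ also decays, $H_U(\phi_k)-\|\phi_k\|_{H^1}^2$ converges to $H_U(\phi)-\|\phi\|_{H^1}^2$. Hence
$$H_U(\phi)+1-\|\phi\|_{H^1}^2\le0.$$
As $\phi$ is tangent, this forces $H_U(\phi)=0$ and $\|\phi\|_{H^1}=1$, contradicting $m_0(\phi)=0$. The constants are uniform on $K$ because the forms depend continuously on $\kappa$.

For $w\equiv n$ and $X=\emptyset$, (4.2) follows from $4\kappa|\int\phi_3\operatorname{div}\phi'|\le\frac12\|\nabla\phi\|_2^2+C\|\phi_3\|_2^2$.

In general, choose a partition $\chi_\infty^2+\sum\chi_x^2=1$ with gradients $O(1/\ell)$, where $\chi_x=1$ on $B_{\ell/6}(x)$ and $\chi_x=0$ outside $B_{\ell/3}(x)$. Localizing $H_w$ and the $H^1$ norm costs $O(1/\ell)\|\phi\|_{H^1}^2$. On each piece, $w$ is $C^2$-close to $U_x$ or to $n$. Summing the two model inequalities proves (4.2). $\square$

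**Lemma 4.3.** *There is a hexagonal crystal $u_\ell$ such that $\psi=u_\ell-w_{\Lambda_\ell}$ satisfies $\|\psi\|_{C^4}=\tilde O(\delta)$. After rescaling to a fixed torus, $\psi$ is continuous in $\ell$ with values in $C^4$.*

*Proof.* Write $w=w_{\Lambda_\ell}$. Let $\mathcal Y^k$ be the space of $H^k$ fields on $\mathbb R^2/\Lambda_\ell$ that are pointwise orthogonal to $w$ and invariant under all symmetries of $\Lambda_\ell$. Define $\mathcal F:\mathcal Y^6\to\mathcal Y^4$ by
$$\mathcal F(\phi)=(I-w\otimes w)\,\rho_{\Pi(w+\phi)}.$$
Then $\|\mathcal F(0)\|_{H^4}=\tilde O(\delta)$. Since $H^4$ is an algebra, the second derivative of $\mathcal F$ is bounded near $0$, uniformly in $\ell$.

The linearization at $0$ is $(I-w\otimes w)(\mathcal L-\lambda_w)$, with quadratic form $H_w$. Invariance under $x\mapsto-x$ gives $m_0(\phi)=0$, so this form is uniformly coercive by Lemma 4.2. The normal component $w\cdot\Delta\phi=-2\nabla w:\nabla\phi-\Delta w\cdot\phi$ is of lower order. Hence Lax–Milgram and elliptic estimates give a uniformly bounded inverse $\mathcal Y^4\to\mathcal Y^6$.

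The contraction principle yields a zero $\phi=\tilde O(\delta)$ in $H^6\subset C^4$, unique in a ball of fixed radius. Uniqueness and the implicit function theorem give continuity in $\ell$.

Put $u_\ell=\Pi(w+\phi)$. Its residual is parallel to $w$ and orthogonal to $u_\ell$, so it vanishes. Elliptic regularity gives smoothness, and $u_\ell$ has the same degree as $w$. $\square$

## 5. Minimizers consist of separated skyrmions

On a large torus the total defect $D(u)$ of a minimizer is not small. We need to show that it is small near *every* point.

**Lemma 5.1.** *For $u\in H^1_{\rm loc}(\mathbb R^2;\mathbb S^2)$ and $y\in\mathbb R^2$, there is $a(y)\in\mathbb R^2\cup\{\infty\}$ with*
$$\|u-U_{a(y)}\|^2_{H^1(B_2(y))}\le C\,D(u;B_2(y)).$$

*Proof.* Let $B=B_2(y)$. The family $\{U_a\}$, including $a=\infty$, is compact in $H^1(B)$. By density we may therefore assume that $u$ is smooth.

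For each $z\in B$, exactly one member $U^z$ of the family satisfies $U^z(z)=u(z)$. It solves $\nabla U^z=P(U^z)$. Since $P$ is Lipschitz, Gronwall's inequality on the segment $[z,x]$ gives
$$|u(x)-U^z(x)|^2\le C\int_0^1|\nabla u-P(u)|^2(z+s(x-z))\,ds.$$
Integrate over $(x,z)\in B\times B$, first in $x$ when $s\ge\frac12$ and first in $z$ otherwise. For some $z$ we obtain $\|u-U^z\|^2_{L^2(B)}\le CD(u;B)$. The gradient estimate follows from $|\nabla(u-U^z)|\le|\nabla u-P(u)|+C|u-U^z|$. $\square$

Fix such a choice of $a(y)$, compatible with the periods if $u$ is periodic. Put
$$\mu(y)=D(u;B_3(y)),\qquad\varrho(y)=|y-a(y)|.$$
Call $y$ *anchored* if $\varrho(y)\le\ell$ and $\theta(\varrho(y))\ge\ell^4\mu(y)^{1/2}$.

If $|y'-y|\le1$, Lemma 5.1 gives $\|U_{a(y)}-U_{a(y')}\|_{L^2(B_1(y))}\le C\mu(y)^{1/2}$. Combining this with (2.7),
$$y\text{ anchored},\ |y'-y|\le1\quad\Longrightarrow\quad|a(y')-a(y)|\le C\ell^{-3}. \tag{5.1}$$
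Also $\|U_{a(y)}-n\|_{H^1(B_2(y))}\le C\theta(\varrho(y))$, so
$$y\text{ not anchored}\quad\Longrightarrow\quad\|u-n\|^2_{H^1(B_2(y))}\le C\big(\ell^8\mu(y)+e^{-2\ell}\big). \tag{5.2}$$

We cut maps off by the projection method of Hardt, Kinderlehrer and Lin [HKL].

**Lemma 5.2.** *On a torus or a square, let $u$ be an $H^1$ map into $\mathbb S^2$. Let $\chi$ be $1$-Lipschitz with values in $[0,1]$, and let $Z=\{0<\chi<1\}$. There is an $H^1$ map $\tilde u$ into $\mathbb S^2$, equal to $u$ on $\{\chi=0\}$ and to $n$ on $\{\chi=1\}$, with*
$$\|\tilde u-n\|_{H^1(Z)}\le C\|u-n\|_{H^1(Z)}.$$

*Proof.* Let $v=\chi n+(1-\chi)u$. For $b\in\mathbb R^3$ with $|b|<\frac12$, let $\pi_b$ be the projection onto $\mathbb S^2$ along rays from $b$. It fixes $\mathbb S^2$ and satisfies $|d\pi_b(v)|\le C/|v-b|$ and $|\pi_b(v)-n|\le C|v-n|$.

Since $\int_{|b|<1/2}|v-b|^{-2}db\le C$, averaging gives a $b$ for which $\tilde u=\pi_b\circ v$ satisfies the bound. To justify membership in $H^1$, approximate $v$ by smooth maps, which omit almost every $b$, and apply Fatou's lemma. $\square$

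Call a torus *large* if all its nonzero periods have length at least $10\ell$.

**Proposition 5.3.** *Let $T$ be large and $0\le\varepsilon\le\ell e^{-\ell}$. Then $D-\varepsilon N$ attains its minimum on $H^1(T;\mathbb S^2)$. Every minimizer satisfies $\sup_y\mu(y)=\tilde O(e^{-\ell})$.*

*Proof.* The functional equals $E-(E_1+\varepsilon)N$, and $|E_1+\varepsilon|<4\pi$ by (2.4). Its part quadratic in $\nabla u$ is therefore positive definite, and the direct method applies. Let $u$ be a minimizer.

*Step 1: anchored points form bounded clusters.* Declare two anchored points equivalent if they are joined by a chain of anchored points with steps of length at most one. We claim that each class has diameter at most $3\ell$.

Otherwise, take such a chain $y_0,\dots,y_k$ with $|y_k-y_0|>3\ell$ and $k$ minimal. It stays within distance $3\ell+1$ of $y_0$, and its even-numbered points are more than one apart. Hence $k\le C\ell^2$. By (5.1), $|a(y_k)-a(y_0)|\le C/\ell$. Since $\varrho\le\ell$ at both ends, $|y_k-y_0|\le2\ell+1$, a contradiction.

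*Step 2: cutting between clusters.* Let $\mathcal B_R$ be the metric ball of radius $R$ about any fixed point of $T$, and put $f(R)=D(u;\mathcal B_R)$. For $R\ge6$, let $S$ be the union of $\mathcal B_R$ and all classes that meet $\mathcal B_{R+1}$. Put
$$\chi=(1-\operatorname{dist}(\cdot,S))_+ .$$
An anchored point either lies in $S$ or is at distance at least one from $S$. So $Z=\{0<\chi<1\}$ contains no anchored point. By Step 1, $Z\subset\mathcal B_{R+3\ell+2}\setminus\mathcal B_R$.

Sum (5.2) over a maximal $1$-separated subset of $Z$. This gives
$$\|u-n\|_{H^1(Z)}^2\le C\ell^8\big[f(R+3\ell+5)-f(R-3)\big]+C(R+\ell)^2e^{-2\ell}.$$
By (2.6), the density of $D-\varepsilon N$ at any map $v$ lies between $\frac12\mathfrak d(v)-C\varepsilon$ and $C(|\nabla v|^2+|v-n|^2)$. Comparing $u$ with the map $\tilde u$ of Lemma 5.2, we get
$$\tfrac12f(R)\le C\|u-n\|^2_{H^1(Z)}+C\varepsilon(R+\ell)^2.$$

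*Step 3: hole filling.* With $\Theta=C\ell^8$, the last two estimates imply, for all $R\ge3$,
$$f(R)\le\frac\Theta{\Theta+1}f(R+4\ell)+C(R+\ell)^2\ell e^{-\ell}.$$
Since $f$ is bounded, iteration gives
$$f(3)\le C\ell^3e^{-\ell}\sum_{k\ge0}(k+1)^2\Big(\frac\Theta{\Theta+1}\Big)^k\le C\ell^{27}e^{-\ell}.\qquad\square$$

**Proposition 5.4.** *Let $u$ be defined on a large torus, or on the plane with $u=n$ outside a bounded set. Suppose $\sup\mu=\tilde O(e^{-\ell})$. Then there are $L=\ell/2-O(\log\ell)$ and a set $X$, periodic or finite respectively, such that:*

1. *distinct points of $X$ are at least $2L-1$ apart;*
2. *$\sup_y\|u-w_X\|_{H^1(B_2(y))}=o(1)$;*
3. *$m_x(u-U_x)=0$ for every $x\in X$;*
4. *$u$ is not identically $n$ on any disc $B_2(y)$ with $\operatorname{dist}(y,X)\le L$;*
5. *$N(u)$ is the number of points of $X$, counted per period in the periodic case.*

*Proof.* Choose $L=\ell/2-C\log\ell$ so that $\theta(L+2)\ge\ell^4\sup\mu^{1/2}$. Then every $y$ with $\varrho(y)\le L+2$ is anchored.

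Let $\mathcal C=\{a(y):\varrho(y)\le L\}$. Take $a=a(y)\in\mathcal C$, with $\varrho(y)\le L$, and a point $y'$ with $|y'-a|\le L+1$. Walk along the segment from $y$ to $y'$ in at most $\ell$ steps of length at most one. By induction and (5.1), every point visited is anchored, and
$$|a(y')-a|\le C\ell^{-2}. \tag{5.3}$$

If $a,a'\in\mathcal C$ and $|a-a'|\le2L$, then (5.3) at their midpoint gives $|a-a'|\le C\ell^{-2}$. So $\mathcal C$ splits into clusters of diameter $O(\ell^{-2})$ that are more than $2L$ apart. Form $X$ by choosing one point from each cluster, periodically in the periodic case.

By (5.3) and Lemma 5.1, $u$ is $o(1)$-close to $U_x$ in $H^1(B_2(y))$ whenever $|y-x|\le L+1$. If $\operatorname{dist}(y,X)>L+1$, then $\varrho(y)>L$, and $u$ is $o(1)$-close to $n$ there. This proves 1 and 2.

If $\operatorname{dist}(y,X)\le L+1$, then
$$\|u-n\|_{L^2(B_2(y))}\ge c\,\theta(L+2)-C\mu(y)^{1/2}>0.$$
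This proves 4, and shows that $X$ is finite in the planar case.

The function $b\mapsto m_b(U_x-U_b)$ vanishes at $b=x$, with invertible derivative $(\int\zeta\,\partial_iU\cdot\partial_jU)_{ij}$. Replacing $U_x$ by $u$ changes it by $o(1)$ in $C^1(B_1(x))$. We can therefore move each $x$ by $o(1)$ to achieve 3, while keeping 1, 2 and 4.

For 5, mollify $u$ and $w_X$ at a small fixed radius. By 2, the results are uniformly close. By 2, the bound $|\nabla w_X|\le C$ and Poincaré's inequality, the mollifications stay near $\mathbb S^2$ at this and all smaller radii. Hence $u$ and $w_X$ have the same degree [BN]. $\square$

## 6. Reduction to one Voronoi cell

### 6.1 An ansatz that is exact on the lattice

A *bond* of a sparse set is a pair of its points at distance less than $1.1\ell$.

Every point of the plane is within $\ell/2$ of the midpoint of a bond of $\Lambda_\ell$. Choose a smooth partition of unity $\{\beta_b\}$ at scale $\ell$, indexed by these bonds. We require that it be equivariant under the symmetries of $\Lambda_\ell$, and that $\beta_b$ be supported within $0.55\ell$ of the midpoint of $b$.

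Fix one bond $b_0$ of $\Lambda_\ell$. For a bond $b$ of any sparse set $X$, let $g_b$ be an isometry taking the midpoint and the line of $b_0$ to those of $b$. With $\psi$ from Lemma 4.3, define
$$\psi_b=g_b\cdot(\beta_{b_0}\psi),\qquad\tilde w_X=\Pi\Big(w_X+\sum_b\psi_b\Big),\qquad\phi_X=\tilde w_X-w_X.$$
The field $\beta_{b_0}\psi$ is invariant under the four isometries preserving $b_0$. So $\psi_b$ does not depend on the choice of $g_b$. The construction commutes with isometries, and
$$\tilde w_{\Lambda_\ell}=u_\ell. \tag{6.1}$$

By Lemmas 4.1(a) and 4.3, $\phi_X=\tilde O(\delta)$ in $C^4$ and $\rho_{\tilde w_X}=\tilde O(\delta)$ in $C^2$. Both vanish at distance greater than $1.1\ell$ from $X$.

Let $V_x$ be the Voronoi cell of $x\in X$. For a constant $C_0$ fixed in the next lemma, define the *site energy*
$$
\begin{aligned}
F_x={}&E(\hat U)-E_1+\tfrac12\sum_{y\in X\setminus\{x\}}W_\ell(|x-y|)-C_0|m_x(\phi_X)|^2\\
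&+\int_{V_x}\Big(\rho_{w_X}\cdot\phi_X+\tfrac12h_{w_X}(\phi_X)-C_0|\rho_{\tilde w_X}|^2\Big).
\end{aligned} \tag{6.2}
$$
Since $W>0$, Lemma 4.1(c) gives, for every site,
$$F_x\ge-\tilde O(\delta^2). \tag{6.3}$$

**Lemma 6.1.** *There is a choice of $C_0$, independent of $\ell$, such that for periodic $u$ and nonempty $X$ as in Proposition 5.4,*
$$D(u)\ge\sum_xF_x+c\|u-\tilde w_X\|_{H^1}^2.$$
*For $X=\Lambda_\ell$, the number $F_x$ equals the defect of $u_\ell$ per cell.*

*Proof.* Put $\phi=u-\tilde w_X$. By property 2 and the Sobolev inequality on discs,
$$\int(\tilde w_X\cdot\phi)^2=\tfrac14\int|\phi|^4=o(1)\|\phi\|_{H^1}^2.$$
By property 3, $m_x(\phi)=-m_x(\phi_X)$. Now (4.1), Lemma 4.2 and Young's inequality give
$$E(u)\ge E(\tilde w_X)-C_0\int|\rho_{\tilde w_X}|^2-C_0\sum_x|m_x(\phi_X)|^2+c\|\phi\|_{H^1}^2.$$
Expand $E(\tilde w_X)$ about $w_X$ by (4.1). Then use Lemma 4.1(b), (2.4) and property 5.

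For $X=\Lambda_\ell$ we have $\rho_{\tilde w_X}=0$ by (6.1), and $m_x(\phi_X)=0$ by symmetry. Both terms containing $C_0$ vanish, which gives the last assertion. $\square$

### 6.2 Regular sites

Let $0<\eta\le10^{-3}$; it will be fixed in Proposition 6.3. Call $x\in X$ *regular* if $X$ contains six points whose polar coordinates $(r_k,\vartheta_k)$ about $x$, indexed cyclically, satisfy
$$r_k=\ell+s_k,\qquad\vartheta_{k+1}-\vartheta_k=\frac\pi3+\frac{\tau_k}\ell,\qquad|s_k|,|\tau_k|\le\eta\ell.$$
The parameters $(s,\tau)$ range over a convex subset of the hyperplane $\sum\tau_k=0$.

At a regular site, $F_x$ depends only on these seven points. To see this, note that any other point of $X$ makes an angle at most $\pi/6+\eta$ with one of the six. By sparseness and the cosine rule, it is at distance at least $1.7\ell$ from $x$. Consequently:

- $V_x$ is a hexagon contained in $B_{0.6\ell}(x)$.
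- The support of $v_y$ misses $V_x$ unless $y$ is one of the seven points.
- The seven points have exactly twelve bonds among them.
- Any other bond has its midpoint at distance at least $\big(\frac12(0.98^2+1.7^2)-0.55^2\big)^{1/2}\ell>1.2\ell$ from $x$. Its correction $\psi_b$ therefore vanishes near $V_x$.

Thus $F_x=F(s,\tau)$ and $|V_x|=\mathcal V(s,\tau)$, where $F$ and $\mathcal V$ are invariant under cyclic shifts of the indices. Moreover,
$$F(s,\tau)=\tfrac12\sum_{k=1}^6W(\ell+s_k)+f(s,\tau),\qquad\|f\|_{C^2}\le e^{-1.05\ell}. \tag{6.4}$$
For the first three terms of (6.2), this is Lemma 4.1(c). The remaining terms are quadratic in $\rho_{w_X}$, $\rho_{\tilde w_X}$, $\phi_X$ and $\nabla\phi_X$. These fields are $\tilde O(\delta)$ together with two derivatives in the space variable and in $(s,\tau)$, by Lemma 4.1(a) and the $C^4$ bound on $\psi$. To handle the moving domain, split $V_x$ into six triangles with vertex $x$ and parametrize each affinely. This costs only powers of $\ell$. So the remaining terms are $\tilde O(\delta^2)$ in $C^2$, which proves (6.4).

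We now define the constants of Theorem 2:
$$p_\ell=-\frac1{\sqrt3\,\ell}\sum_k\partial_{s_k}F(0,0),\qquad\varepsilon_\ell=F(0,0)+\frac{\sqrt3}2\ell^2p_\ell. \tag{6.5}$$
They are continuous in $\ell$ by Lemma 4.3. Since $W'(\ell)=-(1+o(1))W(\ell)$, (6.4) gives (1.2). In particular, $0<\varepsilon_\ell\le\ell e^{-\ell}$.

### 6.3 The site inequality

We need the classical Voronoi bound for disc packings [FT], together with its equality case.

**Lemma 6.2.** *For each $\eta$ there is $c_\eta>0$ such that, if the points of $X$ are at least $(1-c_\eta)\ell$ apart, every non-regular site has $|V_x|\ge(1+c_\eta)\frac{\sqrt3}2\ell^2$.*

*Proof.* Scale to $\ell=1$ and put $x=0$. First suppose that $X$ is $1$-separated. Let $B$ be the open disc of radius $1/\sqrt3$ about $0$.

Each $y\in X$ with $0<|y|<2/\sqrt3$ cuts off from $B$ a cap of half-angle $\alpha_y\le\pi/6$. These caps are disjoint, because three $1$-separated points cannot lie in an open disc of radius $1/\sqrt3$. Hence $\sum\alpha_y\le\pi$. The function $(\alpha-\sin\alpha\cos\alpha)/\alpha$ is strictly increasing on $(0,\pi/6]$, so
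$$|V_0\cap B|=\frac13\Big(\pi-\sum_y(\alpha_y-\sin\alpha_y\cos\alpha_y)\Big)\ge\frac{\sqrt3}2.$$
Equality requires six caps of half-angle $\pi/6$, that is, a regular hexagon of neighbors at distance one.

The lemma follows by compactness, since $|V_0\cap B|$ is continuous under local convergence of separated sets. $\square$

**Proposition 6.3.** *Let the points of $X$ be at least $\ell-O(\log\ell)$ apart. For large $\ell$, every $x\in X$ satisfies*
$$S_x:=F_x+p_\ell|V_x|-\varepsilon_\ell\ge0.$$
*Equality holds only if $x$ is regular with $s=\tau=0$.*

*Proof.* *Regular sites.* Here $S_x=S(s,\tau)$, and $S(0,0)=0$ by (6.5). The differential of $S$ at $0$ is invariant under cyclic shifts. Since $\sum\tau_k=0$, it is a multiple of $\sum s_k$. When $\tau=0$ and all $s_k$ equal $\bar s$, we have $\mathcal V=\frac{\sqrt3}2(\ell+\bar s)^2$. So the choice of $p_\ell$ makes this multiple zero.

It follows that $S$ is the sum of the first-order Taylor remainders of its three parts: the pair term, $p_\ell\mathcal V$ and $f$. We estimate them with constants independent of $\eta$.

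The function $W$ is convex, and $W''\ge cW(\ell)$ on $[\ell-1,\ell+1]$. If $\eta\ell\ge1$, then
$$W(\ell+s_k)-W(\ell)-W'(\ell)s_k\ge cW(\ell)\min\{s_k^2,|s_k|\}\ge\frac{cW(\ell)}{\eta\ell}s_k^2\ge\frac c\eta\,p_\ell s_k^2.$$

Next, $\mathcal V(s,\tau)=\ell^2\mathcal V_1(s/\ell,\tau/\ell)$ for a fixed smooth function $\mathcal V_1$, and
$$\mathcal V_1(0,\tau)=\frac14\sum_k\tan\Big(\frac\pi6+\frac{\tau_k}2\Big).$$
Its Hessian in $\tau$ is positive definite at $0$. For small $\eta$, the remainder of $\mathcal V$ is therefore at least $c|\tau|^2-C|s|^2$.

By (6.4), the remainder of $f$ is $o(p_\ell)(|s|^2+|\tau|^2)$. Altogether,
$$S\ge p_\ell\Big[\Big(\frac c\eta-C-o(1)\Big)|s|^2+(c-o(1))|\tau|^2\Big].$$
Fix $\eta$ small. Then $S\ge cp_\ell(|s|^2+|\tau|^2)$ for large $\ell$.

*Non-regular sites.* By (6.3), (6.5) and Lemma 6.2,
$$S_x\ge c_\eta\tfrac{\sqrt3}2\ell^2p_\ell-F(0,0)-\tilde O(\delta^2)\ge(c_\eta\ell-4)\,W(\ell)>0.\qquad\square$$

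## 7. Proofs of the theorems

### Proof of Theorem 2

Inequality (1.3) and its equality case are unchanged on passing to a finite cover of $T$. So we may assume that $T$ is large. By (2.4), the claim is
$$D(u)-\varepsilon_\ell N(u)+p_\ell|T|\ge0.$$
It suffices to prove this for a minimizer $u$ of $D-\varepsilon_\ell N$. Propositions 5.3 and 5.4 provide a set $X$. If $X$ is empty, then $N(u)=0$ and the inequality is strict. Otherwise the Voronoi cells tile $T$, and Lemma 6.1 and Proposition 6.3 give
$$D(u)-\varepsilon_\ell N(u)+p_\ell|T|\ge\sum_xS_x+c\|u-\tilde w_X\|_{H^1}^2\ge0. \tag{7.1}$$

Suppose a map $u$ gives equality in (1.3). Then it is a minimizer, so (7.1) applies to it. Hence $u=\tilde w_X$, and every point of $X$ is surrounded by a regular hexagon of neighbors at distance $\ell$.

Moving from neighbor to neighbor, we see that $X$ contains an isometric copy of $\Lambda_\ell$. By sparseness it contains no other point. By (6.1), $u$ is congruent to $u_\ell$.

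Conversely, $u_\ell$ gives equality by (6.5) and the last assertion of Lemma 6.1. $\square$

### Proof of Theorem 1

Proposition 3.1 gives $\kappa_c$ and $M>0$.

(a) At $\kappa=\kappa_c$, identity (2.4) reads $E=D\ge0$ in every degree. If $D(u)=0$, Lemma 5.1 shows that $u$ is one of the maps $U_a$. The only periodic one is $n$.

For $\kappa<\kappa_c$, the energy is a strict convex combination of the energies with couplings $\kappa_c$ and $0$. The conclusion follows.

(b) Apply Theorem 2 with $K$ a compact neighborhood of $\kappa_c$ in $(0,\kappa_*)$. By (1.2), for $\ell_0$ large, $\varepsilon_{\ell_0}$ is bounded below on $K$ by a positive constant. Also $\varepsilon_\ell\to0$ as $\ell\to\infty$.

For $\kappa$ slightly above $\kappa_c$, the intermediate value theorem therefore gives $\ell\ge\ell_0$ with $\varepsilon_\ell=-E_1(\kappa)$. Then (1.3) reads
$$\bar E(u)\ge-p_\ell=\bar E(u_\ell),$$
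with the stated equality case.

Now let $u\in H^1_{\rm loc}$, and let $Q_R$ be a square of side $R$. Since $-p_\ell<0$, we may assume that $\int_{Q_R}e(u)\le0$. From $e(u)\ge\frac14|\nabla u|^2-C$ we get $\int_{Q_R}|\nabla u|^2\le CR^2$.

Among the outermost $\lfloor\sqrt R\rfloor$ concentric layers of unit width, one has Dirichlet energy at most $CR^{3/2}$. Use Lemma 5.2 to cut $u$ off to $n$ across that layer, and extend the result periodically. This increases the energy in $Q_R$ by at most $CR^{3/2}$. Hence
$$\int_{Q_R}e(u)\ge-p_\ell R^2-CR^{3/2}.$$

(c) We have $\varepsilon_\ell=-E_1(\kappa)=(M+o(1))\nu$. By (1.2), $\varepsilon_\ell\asymp\ell^{1/2}e^{-\ell}$ and $p_\ell=(2/\sqrt3+o(1))\,\varepsilon_\ell/\ell^2$. Both expansions follow. $\square$

### Proof of Theorem 3

Put $\ell=2Rr_d$. Place $d$ skyrmions, cut off at radius $\ell/2$, in the discs of an optimal packing of $R\Omega$. This competitor has $D=\tilde O(e^{-\ell})$. By (2.4), the same bound holds for every admissible map $u$ of no larger energy.

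Proposition 5.4 applies to each such $u$. It gives exactly $d$ points, at mutual distance at least $2L-1$, with $u$ locally $o(1)$-close to $w_X$.

Since $\Omega$ is Lipschitz, every point outside $R\Omega$ is within a bounded distance of a disc of radius $2$ lying outside $R\Omega$. Property 4 thus gives
$$\operatorname{dist}(X,\mathbb R^2\setminus R\Omega)\ge L-C.$$
As $L=Rr_d-O(\log R)$, this is the asserted packing property.

It remains to prove existence. Take a minimizing sequence $u_j$ whose energies do not exceed that of the competitor, and let $X_j$ be the associated sets. Along a subsequence, $u_j\rightharpoonup u$ in $H^1_{\rm loc}$ and $X_j\to X$, where $X$ has $d$ points. Property 2 passes to the weak limit. The proof of property 5 then gives $N(u)=d$. Since $E$ is weakly lower semicontinuous on this class, $u$ is a minimizer. $\square$
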